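\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=27mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remarks}{\bf Remarks}
\newtheorem*{remark}{\bf Remark}
\def\R{{\mathbb R}} \def\Z{{\mathbb Z}} \def\B{{\mathbb B}} \def\dG{{\mathbb G}}
\def\G{\Gamma} \def\l{\lambda} \def\a{\alpha} \def\ve{\varepsilon} \def\vk{\varkappa}
\def\cN{{\mathcal N}} \def\cE{{\mathcal E}} \def\cK{{\mathcal K}}
\def\gS{{\mathfrak S}} \def\ga{{\mathfrak a}} \def\gc{{\mathfrak c}} \def\gh{{\mathfrak h}}
\def\lan{\langle} \def\ran{\rangle} \def\lap{\lessapprox}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\dist}{dist}
\newcommand{\mn}[1]{[\![#1]\!]}

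\begin{document}

\title[Asymptotics of the total bandwidth]{Asymptotics of the total bandwidth for periodic Schr\"odinger operators in dimensions two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the sum of the lengths of the first $N$ spectral bands of a periodic Schr\"odinger operator in $\R^d$. For $d=2$ we prove that it is asymptotic to $CN^{5/4}$ for every lattice, every smooth magnetic potential and every locally square integrable electric potential. For $d=3$, without a magnetic field, it is asymptotic to $CN$ for almost every lattice, and this fails for the cubic lattice. The constant $C$ is expressed through an explicit random Fourier series. We estimate it from both sides in terms of the lattice and the magnetic holonomies. We also show that the rescaled band functions converge in distribution to this series. The proof rests on a trace formula for the counting function of the fiber operators, which holds in the mean over the energy and uniformly in the quasimomentum.
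\end{abstract}

\maketitle

\section{Introduction}

Periodic Schr\"odinger operators describe an electron in a crystal. The spectrum of such an operator is a union of bands $\sigma_1,\sigma_2,\dots$, and the length of a band shows how strongly the corresponding energy level reacts to a change of the boundary conditions. Our aim is to find the asymptotics of the \emph{total bandwidth}
$$
\gS_N=\sum_{j=1}^N|\sigma_j|\qquad\text{as}\quad N\to\infty .
$$

In dimension one the bands do not overlap, so the question reduces to estimates of gaps. Two-sided estimates are due to Last \cite{L92} for the lattice $\Z$ and to Korotyaev \cite{K98} for the real line.

In higher dimensions the bands overlap, and the spectrum as a set no longer determines the total bandwidth. For periodic discrete graphs Korotyaev and Saburova \cite{KS22} estimated the total bandwidth from both sides; see also \cite{Sa26} for large coupling. They used trace formulas, which are Fourier series in the quasimomentum with coefficients given by the cycles of the quotient graph. They also pointed out the lack of such estimates for multidimensional continuous operators.

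In this paper we treat the continuous case in dimensions two and three, and we obtain exact asymptotics. The role of the cycles is played by the closed geodesics of the torus. Their Fourier series is now infinite and does not converge absolutely. The main difficulty is to control it for all quasimomenta at once, since the point where a band attains its edge changes from band to band.

\subsection{Periodic Schr\"odinger operators}
Let $\G\subset\R^d$, $d\in\{2,3\}$, be a lattice with a fundamental cell $\Omega$, and let $\ell$ be the length of its shortest non-zero vector. Put $\G^*=\{b:\lan b,\G\ran\subset2\pi\Z\}$ and $\B=\R^d/\G^*$. We consider the operator
$$
H=(-i\nabla-A)^2+V\qquad\text{on}\quad L^2(\R^d),
$$
where $A\in C^\infty(\R^d,\R^d)$ and $V\in L^2_{loc}(\R^d,\R)$ are $\G$-periodic. The mean value of $V$ is denoted by $\bar V$.

The operator $H$ is the direct integral of the fiber operators $H(k)$, $k\in\B$, see \cite{Ku16}. In the Fourier representation $H(k)$ acts on $\ell^2(\G^*+k)$, and the free fiber operator $H_0(k)$ is the multiplication by $|\xi|^2$. The eigenvalues $\l_1(k)\le\l_2(k)\le\dots$ of $H(k)$ are continuous in $k$, and $\sigma_j=\l_j(\B)=[\l_j^-,\l_j^+]$.

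Let $\cN(\l,k)=\#\{j:\l_j(k)\le\l\}$, and let $\cN_0$ be the same function for $H_0$. We write $\osc f=\sup_\B f-\inf_\B f$. The \emph{multiplicity of overlapping} is
\begin{equation}\label{mult}
m(\l)=\#\{j:\l_j^-\le\l<\l_j^+\}=\osc\cN(\l,\cdot).
\end{equation}
Denoting by $B_r$ the ball of radius $r$ centred at the origin, we put
$$
w=(2\pi)^{-d}|\Omega||B_1|,\qquad \vk=2(2\pi)^{-\frac{d+1}2}|\Omega|,\qquad p=2d+2 .
$$

\subsection{Cycles and holonomies}
Each $n\in\G\setminus\{0\}$ gives a family of closed geodesics $t\mapsto x+tn$ of the torus $\R^d/\G$. We call them \emph{cycles of index} $n$. Define the flux and the \emph{mean holonomy} by
$$
\phi_n(x)=\int_0^1\lan n,A(x+tn)\ran\,dt,\qquad a_n=\frac1{|\Omega|}\int_\Omega e^{-i\phi_n(x)}dx ,
$$
and put
\begin{equation}\label{ga}
\ga=\sup_{n\ne0}|a_n|\big(\ell/|n|\big)^{\frac{d+1}2}.
\end{equation}
The letter $v$ always denotes a primitive vector of $\G$, taken once from each pair $\pm v$. Only the Fourier modes of $A$ orthogonal to $v$ contribute to $\phi_v$. Hence $|a_v|\to1$ as $|v|\to\infty$, and $0<\ga\le1$. If $A=0$, then $\ga=1$.

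\subsection{A random Fourier series}
Let $\dG$ be the closure of the one-parameter group
$$
\omega(r)=(r|n|\bmod2\pi)_{n\in\G\setminus\{0\}},\qquad r\in\R,
$$
in the infinite-dimensional torus. We equip $\dG$ with its Haar probability measure. For $M=1,2,4,\dots$ define the real trigonometric polynomials
\begin{equation}\label{FM}
F_M(\omega,k)=\sum_{n\in\G,\ 0<|n|<M\ell}\frac{a_n}{|n|^{(d+1)/2}}\cos\Big(\omega_n-\frac{(d+1)\pi}4\Big)e^{i\lan n,k\ran}.
\end{equation}
If the lengths $|v|$ are rationally independent, then $\omega_{mv}=|m|\omega_v$, where the $\omega_v$ are independent uniformly distributed phases. We work under the following assumption.

\medskip
\noindent\textbf{Condition G.} \emph{Either $d=2$ and $\G$ is arbitrary, or $d=3$, $A=0$ and $\G\in\mathscr L$.}
\medskip

Here $\mathscr L$ is a set of lattices of full Lebesgue measure in the space of bases. It is specified in Sections \ref{S3} and \ref{S4}, and it does not depend on $V$. We show in Section \ref{S3} that under Condition G the sums $F_M$ converge in $L^p(\dG,C(\B))$ to a random continuous function $F$. We define
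\begin{equation}\label{gc}
\gc=\gc(\G,A)=\int_{\dG}\osc F(\omega,\cdot)\,d\omega .
\end{equation}

The plan of the paper is the following. Section \ref{S2} contains the main results:

$\bullet$ the asymptotics of the total bandwidth (Theorem \ref{T1});

$\bullet$ limit laws for the band functions, band lengths and overlaps (Theorem \ref{T2}).

\noindent In Section \ref{S3} we state the trace formula and estimate the contribution of short cycles. The trace formula is proved in Section \ref{S4} for the Laplacian and in Section \ref{S5} for Schr\"odinger operators. The main theorems are deduced in Section \ref{S6}, and the examples are discussed in Section \ref{S7}.

\section{Main results}\label{S2}

\subsection{Overview of known estimates}
Lower bounds on the overlap come from the work on the Bethe--Sommerfeld conjecture. For $d=2,3,4$, $A=0$ and sufficiently regular $V$ one has
\begin{equation}\label{low}
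m(\l)\ge c\l^{\frac{d-1}4}\qquad\text{for large }\l,
\end{equation}
see Dahlberg and Trubowitz \cite{DT82}, Skriganov \cite{Sk85}, Parnovski and Sobolev \cite{PS01}, and the account in \cite{P08}. This gives $\gS_N\ge cN^{5/4}$ for $d=2$ and $\gS_N\ge cN$ for $d=3$. For rational lattices in higher dimensions, sharp two-sided bounds on $m(\l)$ were found by Skriganov and Sobolev \cite{SS06}.

For $d=2,3$ upper bounds follow from lattice point estimates, and they miss \eqref{low} by a power. For instance, Huxley's exponent $\frac{131}{208}$ in the circle problem \cite{H03} corresponds to $N^{1.3149\dots}$. Landau's bound for ellipsoids gives $N^{7/6}$ for $d=3$.

For the Laplacian and a \emph{fixed} $k$, the remainder in the circle problem has a limit distribution, see Heath-Brown \cite{HB92} and Bleher, Cheng, Dyson and Lebowitz \cite{BCDL93}. Colzani, Gariboldi and Gigante \cite{CGG18} bounded the normalized remainder in $L^s$ with respect to $k$ and the radius, for $s<6$ if $d=2$ and for $s<4$ if $d=3$. By \eqref{mult}, the bandwidth requires the supremum over $k$.

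\subsection{Asymptotics of the total bandwidth}

\begin{theorem}\label{T1}
Let Condition G hold. Then, as $N\to\infty$,
\begin{equation}\label{main}
\gS_N=\frac{16\,\gc+o(1)}{5(\pi|\Omega|)^{1/4}}\,N^{5/4}\quad\text{if}\ d=2,\qquad\qquad
\gS_N=\big(2\gc+o(1)\big)N\quad\text{if}\ d=3 .
\end{equation}
The constant $\gc$ given by \eqref{gc} satisfies
\begin{equation}\label{two}
2\ga\le\ell^{\frac{d+1}2}\gc\le C\ga^{1/10},
\end{equation}
where $\ga\in(0,1]$ is defined by \eqref{ga} and $C$ is an absolute constant.
\end{theorem}

\begin{remarks}
1) The leading term does not depend on $V$. It does depend on the magnetic field, see Example \ref{E1}. Coulomb singularities are allowed for $d=3$. In that dimension the mean band length lies between $4\ell^{-2}$ and $C\ell^{-2}$, whatever the other two periods are.

2) The proof has four steps.

$\bullet$ For short cycles we prove square root cancellation in $L^p$ (Lemma \ref{Lshort}). Since $p>2d$, this is enough to pass to the supremum over $k$.

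$\bullet$ Long cycles are split into narrow bundles by decoupling. Each bundle counts lattice points near a small cap of the Fermi surface (Proposition \ref{Plong}).

$\bullet$ The magnetic field matters only in the resonance zones. There the fiber operator reduces to Hill operators, and summing their counting functions produces the holonomies (Proposition \ref{Pmag}).

$\bullet$ The electric potential is removed by a Hilbert--Schmidt estimate (Section \ref{Sel}).

3) We use the decoupling theorems of Bourgain and Demeter \cite{BD15} and of Guo, Oh, Zhang and Zorin-Kranich \cite{GOZZ23}, and we iterate them in the manner of Pramanik and Seeger \cite{PrS07}. The conjugation in Section \ref{S5} is a simple form of the gauge transform, see \cite{PS10}. Holonomy integrals appear as spectral invariants in the work of Eskin \cite{E89}.

4) We do not treat $d\ge4$, or magnetic fields for $d=3$. Some restriction on the lattice is necessary for $d=3$, see Example \ref{E2}.
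\end{remarks}

\subsection{Limit laws for the bands}
We put
$$
r_j=(j/w)^{1/d},\qquad s_j=\frac{2\vk}{dw}\,r_j^{\frac{3-d}2}=
\begin{cases}4\big(j/(\pi|\Omega|)\big)^{1/4},&d=2,\\ 2,&d=3.\end{cases}
$$

\begin{theorem}\label{T2}
Let Condition G hold.

i) Let $j$ be uniformly distributed in $\{1,\dots,N\}$. Then the rescaled band function
$$
Y_j(k)=s_j^{-1}\big(r_j^2+\bar V-\l_j(k)\big)
$$
converges in distribution in the space $C(\B)$ to $F$ as $N\to\infty$. In particular, $|\sigma_j|/s_j$ converges in distribution to $\osc F$.

ii) Let $\l$ be uniformly distributed in $[0,E]$. Then $m(\l)/(\vk\l^{(d-1)/4})$ converges in distribution to $\osc F$ as $E\to\infty$, and
\begin{equation}\label{intm}
\int_{-\infty}^Em(\l)\,d\l=\frac{4\vk\gc+o(1)}{d+3}\,E^{\frac{d+3}4}.
\end{equation}
\end{theorem}

\begin{remark}
Thus \eqref{low} gives the true order of the overlap at typical energies. Averaging cannot be avoided. For the Laplacian on the square lattice we have $m(\l)\ge|\cN_0(\l,0)-w\l|$, so $\l^{-1/4}m(\l)$ is unbounded by Hardy's theorem on the circle problem.
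\end{remark}

\subsection{Examples}

\begin{example}\label{E1}
Let $d=2$ and let $A$ be real analytic. If none of the fluxes $\phi_v$ is constant, then $\gc(\G,tA)\to0$ as $t\to\infty$. Otherwise $\inf_t\gc(\G,tA)>0$.
\end{example}

\begin{example}\label{E2}
Let $\G=\Z^3$, $A=0$, and let $V$ be bounded. Then $\gS_N/N\to\infty$.
\end{example}

\section{The trace formula and short cycles}\label{S3}

\subsection{The trace formula}
For a locally bounded function $f(r,k)$ we define the seminorm
$$
\mn{f}=\limsup_{R\to\infty}\frac1R\int_1^R\sup_{k\in\B}|f(r,k)|\,dr .
$$
Up to a constant factor it is enough to estimate the means over the dyadic intervals $[R,2R]$.

\begin{theorem}\label{TF}
Let Condition G hold, and define $X$ by
$$
\cN(r^2+\bar V,k)=wr^d+\vk\,r^{\frac{d-1}2}X(r,k).
$$
Then $\mn{X(r,k)-F_M(\omega(r),k)}\to0$ as $M\to\infty$.
\end{theorem}

We shall use the following consequence. Suppose that the conclusion of Theorem \ref{TF} holds for some operator with $V=0$. Let $\eta=cr^\gamma$, where $c\in\R$ and $0\le\gamma<1$. Then
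\begin{equation}\label{shift}
\cN(r^2+\eta,k)-\cN(r^2,k)=\tfrac d2w\eta r^{d-2}+r^{\frac{d-1}2}f(r,k),\qquad\mn{f}=0 .
\end{equation}
Indeed, the map $r\mapsto\sqrt{r^2+\eta}=r+o(1)$ has derivative $1+o(1)$, and $F_M(\omega(r),k)$ is uniformly continuous in $r$. Hence $\mn{X(\sqrt{r^2+\eta},k)-X(r,k)}=0$, and \eqref{shift} follows.

\subsection{Short cycles}
Let $P$ be a trigonometric polynomial on $\B$ with frequencies $|n|\le2M\ell$. Then $P^{p/2}$ has $O(M^d)$ frequencies, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{Bern}
\sup_\B|P|^p\le\frac{CM^d}{|\B|}\int_\B|P|^p\,dk
\end{equation}
with an absolute constant $C$.

\begin{lemma}\label{Lshort}
There is an absolute constant $\gamma_0$ such that the following holds for every lattice in $\R^2$ and for almost every lattice in $\R^3$. Let $M\ge1$, $R\ge C_\G M^{\gamma_0}$ and
$$
P(r,k)=\sum_{M\ell\le|n|<2M\ell}c_ne^{i(r|n|+\lan n,k\ran)},\qquad|c_n|\le1 .
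$$
Then for each $\ve>0$, with $C_\ve$ depending only on $\ve$,
$$
\Big(\frac1R\int_R^{2R}\sup_k|P(r,k)|^pdr\Big)^{1/p}\le C_\ve M^{\frac{d+1}2-\frac1p+\ve}.
$$
\end{lemma}

\begin{proof}
By scaling we may assume that $\ell=1$. We have $\frac d2+\frac dp=\frac{d+1}2-\frac1p$. So by \eqref{Bern} it is enough to bound the $L^p$-mean of $P$ over $[R,2R]\times\B$ by $C_\ve M^{d/2+\ve}$. The line $\R v$ carries at most $4M/|v|$ terms of $P$, and
\begin{equation}\label{rays}
\sum_{|v|<2M}(M/|v|)^2\le C_\ve M^{d+\ve}.
\end{equation}

Let $d=2$. The cone decoupling theorem \cite[Theorem 1.2]{BD15} states that
$$
\Big\|\sum f_i\Big\|_{L^6(\R^3)}\le C_\ve\delta^{-\ve}\Big(\sum\|f_i\|_{L^6(\R^3)}^2\Big)^{1/2},
$$
if the $\widehat f_i$ are supported in the $\delta$-neighbourhoods of $\delta^{1/2}$-separated generators of the cone $\{(\xi,|\xi|):1\le|\xi|\le2\}$. Since $|\Omega|\ge\sqrt3/2$, distinct rays through our frequencies form angles at least $cM^{-2}$. Multiply $P$ by $\varphi(k/R,r/R)$, where $\varphi$ is a Schwartz function with $|\varphi|\ge1$ on $B_3$ and with $\widehat\varphi$ supported in $B_1$. If $R\ge CM^3$, then after rescaling by $M$ the theorem applies to the sums over the rays, with $\delta\asymp M^{-4}$. Together with \eqref{rays} this gives the bound.

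Let $d=3$. The frequencies of $|P|^8$ in $r$ have the form $\tau=\sum_vm_v|v|$, with at most eight non-zero integers $m_v=O(M)$. We claim that for almost every lattice
\begin{equation}\label{dioph}
|\tau|\ge c_\G M^{-C}\qquad\text{unless all }m_v=0,
\end{equation}
where $C$ is absolute. In lattice coordinates $|v|^2=Q(v)$, where $Q$ is the Gram form. Let $\Pi(Q)$ be the product of the sums $\sum\pm m_v\sqrt{Q(v)}$ over all choices of signs. It is a polynomial in the entries of $Q$, of degree at most $128$ and with integer coefficients. It is non-zero, because square roots of pairwise non-proportional linear forms $Q\mapsto Q(v)$ are linearly independent. By the Remez inequality, the set $\{|\Pi|<t\}$ has measure $O(t^{1/128})$ in any fixed ball. There are $O(M^{24})$ such polynomials for each dyadic $M$, and every factor of $\Pi$ is $O(M)$. So \eqref{dioph} follows from the Borel--Cantelli lemma.

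Take $\gamma_0$ large and fix $k$. By \eqref{dioph}, the mean of $|P|^8$ over $[R,2R]$ differs by at most $1$ from the expectation of $|\sum_vP_v|^8$. Here $P_v=\sum_mc_{mv}e^{i(|m|\omega_v+m\lan v,k\ran)}$, and the phases $\omega_v$ are independent and uniform. The $P_v$ are independent, have mean zero and satisfy $|P_v|\le4M/|v|$. The Marcinkiewicz--Zygmund inequality and \eqref{rays} complete the proof.
\end{proof}

The curve $\omega(r)$ is equidistributed in $\dG$. Letting $R\to\infty$ in Lemma \ref{Lshort}, we obtain
\begin{equation}\label{blocks}
\|F_{2M}-F_M\|_{L^p(\dG,C(\B))}\le C_\ve\,\ell^{-\frac{d+1}2}M^{-\frac1p+\ve}\min\big\{1,\ga M^{\frac{d+1}2}\big\}.
\end{equation}
This proves the convergence $F_M\to F$ stated in the introduction.

\section{Trace formula for the Laplacian}\label{S4}

\subsection{Long cycles}
In this section we use lattice coordinates and write $e(t)=e^{2\pi it}$. For a positive definite quadratic form $Q$, let $\cE_Q$ be the solid ellipsoid with the support function $h_Q=\sqrt Q$. If $\G=T\Z^d$, then
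$$
\cN_0(r^2,k)=\#\big((\Z^d+x)\cap\cE_Q\big),\qquad Q=r^2Q_\G,\quad Q_\G(n)=\frac{|Tn|^2}{4\pi^2},\quad x=\frac{T^tk}{2\pi}.
$$
Let $\psi$ be a real function from a bounded subset of $C^\infty$, supported in $\{\frac12\le|n|\le2\}$. We put
$$
\Delta_M(Q,x)=\sum_{n\in\Z^d}\psi(n/M)\,\widehat1_{\cE_Q}(n)\,e(-\lan x,n\ran).
$$
For $d=3$ let $\cK$ be a closed ball in the cone of positive definite forms, with the Lebesgue measure. For $d=2$ let $\cK=\{t^2Q_\G:t\in I\}$ with the measure $dt$, where $I\subset(0,\infty)$ is a compact interval. Thus for $d=2$ the lattice stays fixed. We denote by $\Av$ the average over $Q\in R^2\cK$ and $x\in\R^d/\Z^d$, and by $\|\cdot\|_p$ the corresponding norm.

\begin{proposition}\label{Plong}
Let $1\le M\le M_*=R^{\frac{d-1}2+\frac1{100}}$. Then for each $\ve>0$
$$
\Av\sup_x|\Delta_M|^p\le C_{\ve}R^{\frac{p(d-1)}2+\ve}\max\{M^{-1},R^{-1/50}\}.
$$
\end{proposition}

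By \eqref{Bern} it is enough to estimate $M^d\|\Delta_M\|_p^p$. Fix a small $\ve>0$ and a dyadic number $K\asymp R^\ve$. We write $f\lap g$ if $f\le C_\ve K^Cg$ with an absolute exponent $C$. A quantity is \emph{negligible} if it is $O(R^{-m})$ for all $m$.

The asymptotics of the Bessel functions gives
$$
\widehat1_{\cE_Q}(n)=\sum_\pm b_\pm(Q,n)\,e(\pm h_Q(n)),\qquad b_+=\overline{b_-}=\sqrt{\det Q}\;b(h_Q(n)),
$$
where $b$ is a symbol of order $-\frac{d+1}2$. It suffices to treat $b_+$. We split $\psi(n/M)$ into $\lap1$ smooth pieces $\psi_1$, whose derivatives of order $j$ are $O((K^3/M)^j)$. After permuting and reflecting the coordinates, each piece is supported where
$$
n=(n',n_d)=s(u,1),\qquad u\in[-2,2]^{d-1},\qquad|s/s_0-1|\le K^{-3},\qquad s_0\asymp M .
$$
Let $\theta$ run over the dyadic cubes of side $\a\le1$ in $[-4,4]^{d-1}$, and let $u_\theta$ be their centres. Take a standard smooth partition of unity $\chi_\theta(u)$ subordinate to the doubled cubes $2\theta$. Put
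$$
\psi_\theta(n)=\psi_1(n)\chi_\theta(u),\qquad S_\theta(Q,x)=\sum_n\psi_\theta(n)\,b_+(Q,n)\,e\big(h_Q(n)-\lan x,n\ran\big).
$$

\subsection{Decoupling}
Let $q=p/3$ and $\mathbf q(\nu)=(\nu_i\nu_j)_{i\le j}$ for $\nu\in\R^{d-1}$. Let $\square$ run over the dyadic cubes of side $1/K$ in $[0,1]^{d-1}$. If $\widehat f_\square$ is supported in the $O(K^{-3})$-neighbourhood of the set $\{(\nu,\mathbf q(\nu)):\nu\in2\square\}$, then
\begin{equation}\label{dec}
\Big\|\sum f_\square\Big\|_{L^p}\le C_\ve K^{(d-1)(\frac12-\frac1q)+\ve}\Big(\sum\|f_\square\|_{L^p}^q\Big)^{1/q}.
\end{equation}
For $d=2$ we have $(p,q)=(6,2)$, and this is the parabola case of \cite{BD15}. For $d=3$ we have $(p,q)=(8,\frac83)$, and \eqref{dec} is a case of \cite[Theorem 1.1]{GOZZ23}. Indeed, that theorem gives the exponent
$$
\max_{0\le i\le2,\ 0\le j\le3}\Big(\frac i2-\frac38\,\mathfrak d_{i,j}-\frac{3-j}4\Big).
$$
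Here $\mathfrak d_{i,j}$ is the least number of variables on which $j$ independent binary quadratic forms can depend after restriction to an $i$-dimensional subspace. We have $\mathfrak d_{2,3}=\mathfrak d_{2,2}=2$ and $\mathfrak d_{2,1}=\mathfrak d_{1,3}=1$, and the other values are $0$. So the maximum is $\frac14$, as required.

\begin{lemma}\label{Ldec}
If $(MR)^{-1/2}\lesssim\a\le1$, then
$$
\Big\|\sum_\theta S_\theta\Big\|_p\lap1+\a^{-(d-1)(\frac12-\frac1q)}\Big(\sum_\theta\|S_\theta\|_p^q\Big)^{1/q},
$$
where on the right $\cK$ is replaced by a fixed, slightly larger set of the same kind.
\end{lemma}

\begin{proof}
Put $S_\tau=\sum_{\theta\subset\tau}S_\theta$ for a dyadic cube $\tau$. Let $\tau$ have the lower corner $u_0$ and the side $\delta\ge K\a$, where $K^3(MR)^{-1/2}\le\delta\le K^{-3}$. We decouple $S_\tau$ into the subcubes $\tau'$ of side $\delta/K$.

Put $\nu=(u-u_0)/\delta$, and note that $s\nu=(n'-u_0n_d)/\delta$ is linear in $n$. Let $y=(y',y'')\in\R^{d-1}\times\R^{d(d-1)/2}$ with $|y|\le2K^4$. We define a translation $\Psi_y$ of the parameters as follows.

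$\bullet$ Translate $x$ so that the phase $h_Q(n)-\lan x,n\ran$ gains $\lan y',s\nu\ran/s_0$.

$\bullet$ If $d=3$, add the form $Rs_0^{-1}\lan y'',\mathbf q(s\nu)\ran$ to $Q$. Then $h_Q(n)$ becomes
$$
s\sqrt{Q(u,1)+Rs_0^{-1}\lan y'',\mathbf q(\nu)\ran}=h_Q(n)+\frac s{s_0}\,\frac{R\lan y'',\mathbf q(\nu)\ran}{2h_Q(u,1)}+O\Big(\frac{|y|^2}{MR}\Big).
$$

$\bullet$ If $d=2$, write $h_Q=rh_\G$ and $g(u)=h_\G(u,1)$. Add $t=y''/(s_0\delta^2)$ to $r$, and add $t\nabla h_\G(u_0,1)$ to $x$. The phase gains $ts\big(g(u)-g(u_0)-g'(u_0)(u-u_0)\big)$, and $g''\asymp1$.

In both cases $\Psi_y$ preserves the measure. It changes $Q$ by a relative amount $O(|y|/(MR\delta^2))=O(K^{-2})$. Note also that $MR\ge K^{12}$.

Fix $z=(Q,x)$. By the formulas above, each term of $S_{\tau'}(\Psi_yz)$ has the form $e(\lan\zeta_n,y\ran)g_n(y/K^4)$. Here all derivatives of $g_n$ are $O(R)$, and
$$
\zeta_n=\big(\nu,c\,\mathbf q(\nu)\big)+O(K^{-3}),
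$$
where $c\asymp1$ depends only on $z$ and $\tau$. Multiply by a smooth cut-off which equals $1$ for $|y|\le K^4$ and $0$ for $|y|\ge2K^4$. Up to a function with a negligible $L^p$-norm, each term then has its Fourier support within $K^{-3}$ of $\zeta_n$. Hence \eqref{dec} applies in the variable $y$.

Take the $L^p$-norm in $z$ and use Minkowski's inequality, which is possible since $q\le p$. By the invariance of the measure we obtain
$$
\|S_\tau\|_p\le C_\ve K^{(d-1)(\frac12-\frac1q)+\ve}\Big(\sum_{\tau'}\|S_{\tau'}\|_p^q\Big)^{1/q}+\text{negligible},
$$
with $\cK$ enlarged by $O(K^{-2})$ on the right. We iterate this $O(1/\ve)$ times. The scales above $K^{-3}$ and below $K^3(MR)^{-1/2}$ are crossed by the triangle and H\"older inequalities, at a cost $\lap1$.
\end{proof}

\subsection{Two lemmas on lattices}
Define the unimodular maps
$$
g_\theta n=\big(\a^{-\frac1d}(n'-u_\theta n_d),\ \a^{1-\frac1d}n_d\big),\qquad
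g_\theta^*m=\big(\a^{\frac1d}m',\ \a^{\frac1d-1}(m_d+\lan u_\theta,m'\ran)\big).
$$
The lattices $g_\theta\Z^d$ and $g_\theta^*\Z^d$ are dual to each other. Let $\gh_\theta$ be the maximum of $1$ and the inverse lengths of their shortest vectors. Since $d\le3$, Minkowski's second theorem and the transference theorem show that the successive minima $l_1,\dots,l_d$ of either lattice satisfy
\begin{equation}\label{minima}
\prod_i(1+1/l_i)\lesssim\gh_\theta .
\end{equation}
In particular, a unit ball contains $O(\gh_\theta)$ points of either lattice.

\begin{lemma}\label{Lh}
If $0<\gamma<d$, then $\sum_\theta\gh_\theta^\gamma\lesssim\a^{1-d}$.
\end{lemma}

\begin{proof}
It suffices to show that $\gh_\theta\ge t$ for $O(\a^{1-d}t^{-d})$ cubes, when $t\ge2$.

Suppose that $0<|g_\theta n|\le1/t$, and put $L=\a^{1/d-1}/t$. Then $0<|n_d|\le L$ and $|n'-u_\theta n_d|\le\a L$. Given $n_d$, there are $O(|n_d|^{d-1})$ choices of $n'$, and then $O((L/|n_d|)^{d-1})$ cubes. The total is $O(L^d)$.

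Suppose that $0<|g^*_\theta m|\le1/t$, and put $L=\a^{-1/d}/t$. Then $0<|m'|\le L$ and $|m_d+\lan u_\theta,m'\ran|\le\a L$. Given $m'$, there are $O(|m'|)$ choices of $m_d$, and then $O(\a^{2-d}L/|m'|)$ cubes. The total is $O(\a^{2-d}L^d)$.
\end{proof}

The next lemma is a simple variant of the mean value theorems of Siegel and Rogers \cite{R55}.

\begin{lemma}\label{Lmv}
Let $\mathcal G\subset GL_3(\R)$ be compact, let $j\in\{2,3\}$, and let $W\ge0$ be a Borel function on $(\R^3)^j$. Then
$$
\int_{\mathcal G}\sum W(Gm_1,\dots,Gm_j)\,dG\le C_{\mathcal G}\int W ,
$$
where the sum is taken over linearly independent $m_1,\dots,m_j\in\Z^3$.
\end{lemma}

\begin{proof}
Let $j=3$, and let $U$ be the matrix with the columns $m_i$. The substitution $Y=GU$ turns the left side into
$$
\int W(Y)\sum_{U:\ YU^{-1}\in\mathcal G}|\det U|^{-3}\,dY .
$$
In this sum $|\det U|\asymp D=|\det Y|$. The rows of $U$ lie in the ellipsoid $\{aY:|a|\le C\}$ of volume $O(D)$. If the sum is not empty, this ellipsoid contains three independent integer vectors, and so it contains $O(D)$ integer points. Thus there are $O(D^3)$ terms, and the sum is bounded.

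For $j=2$, complete $m_1,m_2$ by a coordinate vector and apply the case $j=3$ to the function $W(y_1,y_2)1_{|y_3|\le C}$.
\end{proof}

\subsection{Proof of Proposition \ref{Plong}}
\emph{Case 1: $M\le R^{\frac{d-1}{d+1}}$.} Take $\a\asymp M^{-d/(d-1)}$. Then $MR\a^2\gtrsim1$, and $g_\theta$ maps the support of $\psi_\theta$ into a bounded set. So $S_\theta$ has $O(\gh_\theta)$ terms, each of size $O(R^{\frac{d-1}2}M^{-\frac{d+1}2})$. Interpolating between Parseval's identity and the trivial bound, we get
$$
\|S_\theta\|_p\lesssim R^{\frac{d-1}2}M^{-\frac{d+1}2}\gh_\theta^{1-1/p}.
$$
Since $q(1-\frac1p)=\frac{2d+1}3<d$, Lemmas \ref{Ldec} and \ref{Lh} give $\|\Delta_M\|_p\lap R^{\frac{d-1}2}M^{-\frac12}$. This is the required bound, because $d-\frac p2=-1$.

\smallskip
\emph{Case 2: $M>R^{\frac{d-1}{d+1}}$.} Put
$$
\rho=\begin{cases}1,&d=2,\\(M/\sqrt R)^{6/25},&d=3,\end{cases}\qquad
\a\asymp(\rho/R)^{\frac d{d+1}},\qquad\mu=\frac{(R\a)^{d-1}}M .
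$$
Then $\a\le R^{-1/2}$, $\mu\lesssim1$ and $\Lambda=MR\a^2\asymp\rho^d/\mu\gtrsim1$. For $d=3$ we have $\mu\asymp\rho^{-8/3}$.

\emph{Reduction to counting.} By the Poisson formula, $S_\theta=\sum_{m\in\Z^d}\Phi_+(x+m)$, where
$$
\Phi_\pm(\xi)=\int\psi_\theta(n)\,b_\pm(Q,n)\,e\big(\pm h_Q(n)-\lan\xi,n\ran\big)\,dn .
$$
Let $\xi_\theta=\nabla h_Q(u_\theta,1)$ be the point of $\partial\cE_Q$ with the outer normal $(u_\theta,1)$. Put
$$
\Pi=\big\{\xi:\ |\xi'|\le K^4/(M\a),\ \ |\lan\xi,(u_\theta,1)\ran|\le K^4/M\big\}.
$$
Substitute $n=M(\a z'+u_\theta z_d,z_d)$. Then $z$ is bounded, the derivatives of order $j$ of $\psi_\theta$ are $O(K^{3j})$, and all derivatives of $h_Q(n)-\lan\xi_\theta,n\ran$ are $O(\Lambda)$. Integration by parts shows that $\Phi_\pm$ is negligible and rapidly decreasing outside $\pm\xi_\theta+\Lambda\Pi$. These two sets are disjoint.

On the other hand, $\Phi_++\Phi_-=1_{\cE_Q}*\widehat\psi_\theta$. The function $\widehat\psi_\theta$ has zero integral and $L^1$-norm $\lap1$, and it is negligible outside $\Pi$. Hence $|\Phi_+|\lap1$, and $\Phi_+(\xi)$ is negligible unless $\xi+\Pi$ meets $\partial\cE_Q$. At such a boundary point the normal is within an angle $\lap\a$ of $(u_\theta,1)$. Therefore
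$$
\dist(\xi,\partial\cE_Q)\lap M^{-1}+(M\a)^{-2}R^{-1}\lesssim M^{-1}.
$$
Up to a negligible term we obtain $|S_\theta|\lap Z_\theta$, where $Z_\theta$ is the number of points of $\Z^d+x$ in the set
$$
\Sigma_\theta=\big\{\xi:\ \dist(\xi,\partial\cE_Q)\le K^C/M,\ \ |\xi-\xi_\theta|\le K^CR\a\big\}.
$$
Integration in $x$ gives $\Av Z_\theta\lap\mu$.

\emph{Points on lines and planes.} The set $g_\theta^*\Sigma_\theta$ has diameter $\lap\rho$. It lies within the vertical distance $\lap\mu\rho^{1-d}\lesssim1/\rho$ of the graph of a concave function, which has gradient $\lap1$ and Hessian eigenvalues $\asymp-1/\rho$. Hence any line meets this set in at most two pieces of diameter $\lap1$.

Consider a coset of a sublattice of $g_\theta^*\Z^d$ with the successive minima $l'_1,\dots,l'_j$. Its points in $g_\theta^*\Sigma_\theta$ lie on $\lap\prod_{i\ge2}(1+\rho/l'_i)$ lines parallel to its shortest vector. Each line carries $\lap1+1/l'_1$ of them. By \eqref{minima}, an affine subspace of dimension $j$ contains at most
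\begin{equation}\label{Lj}
L_j=C_\ve K^C\gh_\theta\,\rho^{j-1},\qquad j=1,\dots,d,
\end{equation}
of the points counted by $Z_\theta$.

\emph{Moments.} We claim that
\begin{equation}\label{mom}
\sum_\theta(\Av Z_\theta^p)^{1/3}\lap\a^{1-d}\mu^{1/3}.
\end{equation}
For $d=2$ we have $Z_\theta\lap\gh_\theta$ by \eqref{Lj}. Thus $\Av Z_\theta^6\lap\mu\gh_\theta^5$, and \eqref{mom} follows from Lemma \ref{Lh}.

Let $d=3$. Denote by $T_{j,\theta}$ the number of affinely independent ordered $j$-tuples among the points counted by $Z_\theta$. If $Z_\theta>2L_1$, then $T_{3,\theta}\ge Z_\theta^3/4$. If $Z_\theta>2L_2$, then $T_{4,\theta}\ge Z_\theta^4/8$. Hence $Z_\theta^8\lesssim Z_\theta L_1^7+T_{3,\theta}L_2^5+T_{4,\theta}L_3^4$, and
\begin{equation}\label{Z8}
\Av Z_\theta^8\lap\mu\gh_\theta^7+\gh_\theta^5U_\theta,\qquad U_\theta=\Av\big(\rho^5T_{3,\theta}+\rho^8T_{4,\theta}\big).
\end{equation}

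Write $\cE_Q=G^{-1}B_R$. The average over $Q$ is bounded by a constant times an integral over $G$ in a compact subset of $GL_3(\R)$. The map $G$ sends each $\Sigma_\theta$ into a spherical shell $\Sigma$ of radius $R$ and thickness $\lap1/M$. Every point belongs to $\lap1$ of the sets $\Sigma_\theta$. Therefore $\sum_\theta\int T_{j,\theta}\,dx\lap\sum W(Gm_1,\dots,Gm_{j-1})$, with the sum as in Lemma \ref{Lmv} and
$$
W(y)=\big|\{\xi\in\Sigma:\ \xi+y_i\in\Sigma\ \text{for all}\ i\}\big|\ \prod_i1_{|y_i|\le K^CR\a}.
$$
We have $\int W\lap R^2M^{-1}\mu^{j-1}=\a^{-2}\mu^j$. Thus Lemma \ref{Lmv} gives
$$
\sum_\theta U_\theta\lap\a^{-2}(\rho^5\mu^3+\rho^8\mu^4)\lesssim\a^{-2}\mu .
$$
By \eqref{Z8} and H\"older's inequality, the left side of \eqref{mom} is
$$
\lap\mu^{1/3}\sum\gh_\theta^{7/3}+\Big(\sum\gh_\theta^{5/2}\Big)^{2/3}\Big(\sum U_\theta\Big)^{1/3}.
$$
Now \eqref{mom} follows from Lemma \ref{Lh}.

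\emph{Conclusion.} Since $q/p=\frac13$, Lemma \ref{Ldec} and \eqref{mom} yield
$$
M^d\|\Delta_M\|_p^p\lap M^d\a^{-p(d-1)/2}\mu .
$$
For $d=2$ the right side is $\asymp MR^{7/3}\le R^{3-1/50}$. For $d=3$ we have $M/\sqrt R\le R^{0.51}$, and the right side is
$$
\asymp M^3R^6\rho^{-26/3}=R^{15/2}(M/\sqrt R)^{23/25}\le R^{8-1/50}.
$$
This proves the proposition. \qed

\subsection{Proof of Theorem \ref{TF} for $A=0$, $V=0$}
Let $R$ be dyadic. Take an even function $\beta\in C_0^\infty(B_{1/2})$ with $\beta(0)=1$ and $\widehat\beta\ge0$. For $Q=r^2Q_\G$ put
$$
\widetilde\cN(r,x)=\sum_n\beta(n/M_*)\,\widehat1_{\cE_Q}(n)\,e(-\lan x,n\ran).
$$
This is the counting function smoothed in $x$ by a rapidly decreasing probability density of width $1/M_*$. Hence, for $t=R^{1/200}/M_*$ and large $R$,
$$
\widetilde\cN(r-t,x)-1\le\cN_0(r^2,k)\le\widetilde\cN(r+t,x)+1,\qquad r\in[R,2R].
$$
Here $t\to0$ and $R^{d-1}t=o(R^{(d-1)/2})$. So it is enough to prove the approximation for $\widetilde\cN$ on $[R/2,4R]$.

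The term $n=0$ equals $wr^d$. Using a smooth dyadic partition of unity, we split the other terms into a part with $|n|\lesssim M_1=R^{1/(2\gamma_0)}$ and $O(\log R)$ sums $\Delta_M$ with $M_1\le M\le M_*$.

By Proposition \ref{Plong}, $\Av\sum_M\sup_x|\Delta_M|=O(R^{(d-1)/2-c})$ for some $c>0$. For $d=2$ this gives
\begin{equation}\label{tail}
\frac1R\int_{R/2}^{4R}\sum_M\sup_x|\Delta_M(r^2Q_\G,x)|\,dr=o\big(R^{\frac{d-1}2}\big).
\end{equation}
For $d=3$, divide the left side of \eqref{tail} by $R$, integrate over $Q_\G$ in a ball, and sum over dyadic $R$. The result is finite, so \eqref{tail} holds for almost every lattice. We define $\mathscr L$ as the set of lattices which satisfy both \eqref{dioph} and \eqref{tail}.

We return to the original coordinates. The part with $|n|\lesssim M_1$ equals
$$
\vk\,r^{\frac{d-1}2}\sum_{n\ne0}\frac{c_n}{|n|^{(d+1)/2}}\Big(\cos\big(r|n|-\tfrac{(d+1)\pi}4\big)+O\Big(\frac1{r|n|}\Big)\Big)e^{i\lan n,k\ran}.
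$$
The cut-offs $c_n$ do not depend on $r$, satisfy $|c_n|\le1$, and tend to $1$ as $R\to\infty$. The $O$-terms contribute $O(R^{-1}\log R)$ to the sum. For a fixed dyadic $M_0$, the terms with $|n|<M_0\ell$ give $F_{M_0}(\omega(r),k)+o(1)$. By Lemma \ref{Lshort}, the supremum over $k$ of the remaining sum has mean $O(M_0^{-1/(2p)})$. \qed

\section{Trace formula for Schr\"odinger operators}\label{S5}

\subsection{Magnetic potentials}
Let $d=2$ and $V=0$. Adding the gradient of a periodic function to $A$ changes neither $\cN$ nor $a_n$. Adding a constant vector shifts $k$ in the same way in $\cN$ and in $F_M$. So we assume that $\operatorname{div}A=0$ and that $A$ has mean zero.

Given $v$, we denote by $\parallel$ and $\perp$ the coordinates along $v$ and across $v$. Each $b\in\G^*\setminus\{0\}$ is orthogonal to exactly one $v$. Therefore
$$
A=\sum_vA_v(x_\perp)\frac v{|v|},\qquad\phi_{mv}=m|v|A_v .
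$$
The scalar function $A_v$ has period $|\Omega|/|v|$ and mean zero, and $|A_v|\le C|v|^{-3}\|A\|_{C^3}$. Since $\sum_mm^{-3/2}\min\{1,mt\}\lesssim t^{1/2}$, the series
$$
G_A(r,k)=\sum_{n\ne0}\frac{a_n-1}{|n|^{3/2}}\cos\Big(r|n|-\frac{3\pi}4\Big)e^{i\lan n,k\ran}
$$
converges absolutely and uniformly. For the same reason $|G_A-G_{A'}|\le C\|A-A'\|_{C^3}^{1/2}$.

\begin{proposition}\label{Pmag}
For all large $r$ and all $k\in\B$,
$$
\cN_0(r^2-Cr^{2/5},k)-Cr^{0.49}\le\cN(r^2,k)-\vk\,r^{1/2}G_A(r,k)\le\cN_0(r^2+Cr^{2/5},k)+Cr^{0.49}.
$$
\end{proposition}

\begin{proof}
We discard the term $|A|^2$ and the Fourier modes of $A$ with $|b|>r^{1/100}$. This moves the eigenvalues near $r^2$ by $O(1)$ and changes $G_A$ by $O(1/r)$. There remain $O(r^{1/50})$ directions $v$, all with $|v|\lesssim r^{1/100}$. The fiber operator becomes $H_0+W$, where $W=2i\lan A,\nabla\ran$.

\smallskip
\emph{Step 1: conjugation.} We say that a matrix on $\G^*+k$ has the symbol $f_b(\xi)$, $b\in\G^*$, if $f_b(\xi)$ is its entry in the position $(\xi+\frac b2,\xi-\frac b2)$. The commutator of the matrices with the symbols $f$ and $g$ has the symbol
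\begin{equation}\label{comm}
\sum_{b'+b''=b}\Big(f_{b'}\big(\xi+\tfrac{b''}2\big)g_{b''}\big(\xi-\tfrac{b'}2\big)-f_{b'}\big(\xi-\tfrac{b''}2\big)g_{b''}\big(\xi+\tfrac{b'}2\big)\Big).
\end{equation}
Put $L=r^{2/3}$. We say that $f$ has \emph{size} $a$ if $|\partial^jf_b|\le C_{j,m}\,aL^{-|j|}(1+|b|)^{-m}$ on $B_{2r}$ for all $j,m$. By \eqref{comm} and the mean value theorem, the commutator of symbols of sizes $a$ and $a'$ has size $aa'/L$. A symbol of size $a$ supported in $B_{2r}$ defines an operator of norm $O(a)$.

Let $\chi\ge0$ be smooth and even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put
$$
\chi_*(\xi)=\chi\big(4(|\xi|/r-1)\big),\qquad\chi_b(\xi)=\chi\big(\lan\xi,b\ran/(L|b|)\big).
$$
The symbol of $W$ is $W_b=-2\lan\widehat A_b,\xi\ran$, and it has size $r$. We write $W=W^{res}+W^{nr}+W^{out}$, according to the cut-offs $\chi_*\chi_b$, $\chi_*(1-\chi_b)$ and $1-\chi_*$.

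Let $S$ have the symbol $W_b\chi_*(1-\chi_b)/(2\lan\xi,b\ran)$, of size $r/L$. Then $S$ is a finite skew-Hermitian matrix, and $[H_0,S]=W^{nr}$. Taylor's formula gives
\begin{equation}\label{conj}
e^S(H_0+W)e^{-S}=H_0+W^{res}+W^{out}+[S,W-\tfrac12W^{nr}]+O(r^3/L^4),
\end{equation}
where $r^3/L^4=r^{1/3}$. The commutator in \eqref{conj} has size $r^2/L^2=r^{2/3}$. Outside the union $\mathcal U$ of the strips $\{|\xi_\perp|\le r^{4/5}\}$ the same computation holds with $r^{4/5}$ in place of $L$, and it gives $r^{2/5}$.

A Hermitian matrix lies between $\pm$ the diagonal matrix of its absolute row sums. Hence $\cN(r^2,k)$ lies between the numbers of eigenvalues $\le r^2$ of the two operators $H_0+W^{res}\pm\Theta$. Here $\Theta$ is the multiplication by
$$
\Theta(\xi)=\begin{cases}Cr^{2/5},&||\xi|-r|<r/5,\ \ \xi\notin\mathcal U,\\ Cr^{2/3},&||\xi|-r|<r/5,\ \ \xi\in\mathcal U,\\ C(r+|\xi|),&||\xi|-r|\ge r/5 .\end{cases}
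$$

\smallskip
\emph{Step 2: the diagonal part.} The counting function of $H_0\pm\Theta$ at $r^2$ differs from $\cN_0(r^2\mp Cr^{2/5},k)$ at most by the number of $\xi\in\mathcal U\cap(\G^*+k)$ with $||\xi|-r|\le Cr^{-1/3}$. This region consists of $O(r^{1/50})$ pieces. Each piece is majorized by a function
$$
g(\xi)=\chi\big(cr^{1/3}(|\xi|-r)\big)\,\chi\big(cr^{1/5}(\arg\xi-\vartheta)\big),\qquad\int g=O(r^{7/15}).
$$
Integrate by parts in the polar coordinates. We see that $\widehat g(n)$ is negligible, unless $|n|\le r^{1/3+\ve}$ and $\pm n$ lies within an angle $O(r^{-1/5})$ of the direction $\vartheta$. In the latter case $\widehat g(n)=O(r^{1/6}|n|^{-1/2})$ by the second derivative test. The two sectors contain $O(M+M^2r^{-1/5})$ lattice points with $|n|\le M$. By the Poisson formula each piece contains $O(r^{7/15+2\ve})$ points. The total is $O(r^{0.49})$.

\smallskip
\emph{Step 3: the resonance zones.} The zones $\{|\xi_\perp|\le3L,\ r/3\le|\xi_\parallel|\le2r\}$ corresponding to different $v$ are disjoint. The set $\G^*+k$ splits into rows, on each of which $\xi_\parallel$ takes a fixed value from $(\lan v,k\ran+2\pi\Z)/|v|$. The operator $W^{res}$ is an orthogonal sum of blocks, one for each row of each zone. We compute how much each block changes the counting function of $H_0\pm\Theta$.

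Put $y=r-|\xi_\parallel|$ and $y_0=10r^{1/3}$. If $|y|>y_0$, then on the block $|\xi|^2-r^2$ has a fixed sign and modulus at least $L^2$. The perturbations are $O(r)$ there, so the count does not change.

Let $|y|\le y_0$. Then $\Theta=Cr^{2/3}$ on the block. So the change equals the difference between the counting functions of $H_0+W_v^{res}$ and $H_0$ on the whole row, at an energy $r^2+O(r^{2/3})$. Here $W_v=-2\xi_\parallel A_v$ is the part of $W$ corresponding to $v$. Apply Step 1 to $W_v$ alone; the conjugation then preserves the row. It shows that, at the cost of another shift of the energy by $O(r^{2/3})$, we may replace $H_0+W_v^{res}$ by
$$
H_0+W_v=\xi_\parallel^2-\frac{d^2}{dx_\perp^2}-2\xi_\parallel A_v(x_\perp).
$$
This is a Hill operator on $[0,|\Omega|/|v|]$ with quasi-periodic boundary conditions.

Thus we must count the non-positive eigenvalues of $-d^2/dx_\perp^2-P$, where
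$$
P=2r(y+\epsilon A_v)+O(r^{2/3}),\qquad\epsilon=\operatorname{sign}\xi_\parallel .
$$
The function $P$ is a trigonometric polynomial of degree $O(r^{1/100})$. Cut the interval into $O(r^{1/100})$ pieces, on each of which either $P\le1$, or $P\ge1$ and $P$ is monotone. Each cut and each piece of the first kind contribute $O(1)$. On a piece of the second kind the Pr\"ufer angle satisfies $\varphi'=\sqrt P+\frac{P'}{4P}\sin2\varphi$. Hence the count equals $\frac1\pi\int\sqrt{P_+}+O(r^{1/100}\log r)$.

For a given $v$ there are $O(|v|r^{1/3})$ such rows, spaced by $h=2\pi/|v|$. The term $O(r^{2/3})$ in $P$ changes the sum over these rows by $O(|v|r^{1/3})$, since
$$
\sum_{|y|\le y_0}r^{1/6}\big(|y+a|+r^{-1/3}\big)^{-1/2}\lesssim|v|r^{1/3}\qquad\text{for bounded }a .
$$
Up to $O(r^{0.4})$, the total change is therefore
\begin{equation}\label{rows}
\frac{\sqrt{2r}}\pi\sum_v\sum_{\epsilon=\pm1}\int_0^{|\Omega|/|v|}\sum_{|y|\le y_0}\Big(\sqrt{(y+\epsilon A_v)_+}-\sqrt{y_+}\Big)\,dx_\perp .
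\end{equation}

\smallskip
\emph{Step 4: summation over the rows.} Let $y_1$ be the largest value of $y$ in the inner sum. For bounded $a$ the Euler--Maclaurin formula gives
$$
\sum_{|y|\le y_0}\sqrt{(y+a)_+}=\sqrt h\,\zeta_*\Big(\frac{y_1+a}h\Big)+\frac2{3h}\Big(y_1+a+\frac h2\Big)^{3/2}+O\big(y_0^{-1/2}\big).
$$
Here $\zeta_*$ is the $1$-periodic extension of the Hurwitz function $\zeta(-\frac12,t)$ from $0<t\le1$. By Hurwitz's formula,
$$
\zeta_*(t)=\frac{\sqrt\pi}{(2\pi)^{3/2}}\sum_{m\ge1}m^{-3/2}\cos\Big(2\pi mt-\frac{3\pi}4\Big).
$$
Since $A_v$ has mean zero, the terms with the power $\frac32$ cancel after integration, up to $O(|v|y_0^{-1/2})$. All these errors contribute $O(r^{0.4})$ to \eqref{rows}. Finally,
$$
2\pi(y_1+\epsilon A_v)/h\equiv r|v|-\epsilon\big(\lan v,k\ran-\phi_v\big)\pmod{2\pi}.
$$
Adding the terms with $\epsilon=\pm1$, we find that the main term of \eqref{rows} is
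$$
\vk\,r^{1/2}\sum_v\sum_{m\ne0}\frac{a_{mv}-1}{|mv|^{3/2}}\cos\Big(r|mv|-\frac{3\pi}4\Big)e^{im\lan v,k\ran}=\vk\,r^{1/2}G_A(r,k).
$$
Together with Steps 1 and 2 this proves the proposition.
\end{proof}

The difference between the sums \eqref{FM} for $A$ and for the zero potential tends to $G_A$ uniformly. So Theorem \ref{TF} for $V=0$ follows from Proposition \ref{Pmag}, the free case and \eqref{shift}.

\subsection{Electric potentials}\label{Sel}
We now complete the proof of Theorem \ref{TF}. We may assume that $\bar V=0$. Let $T=T(k)$ be the fiber operator with $V=0$, and let $\cN_T$ be its counting function.

\begin{lemma}\label{LHS}
Let $\eta>0$ and $D=(|T-\l|+\eta)^{-1/2}$. Then
$$
\cN_T(\l-\eta,k)-4\|DVD\|_{HS}^2\le\cN(\l,k)\le\cN_T(\l+\eta,k)+4\|DVD\|_{HS}^2 .
$$
\end{lemma}

\begin{proof}
The number $\cN(\l,k)$ is the largest dimension of a subspace on which the form $D(T-\l)D+DVD$ is non-positive. The first term is $\ge\frac12$ on the spectral subspace $\{T>\l+\eta\}$, and it is $\le-\frac12$ on $\{T\le\l-\eta\}$. The second term has at most $4\|DVD\|^2_{HS}$ eigenvalues of modulus $\ge\frac12$. The claim follows from the min-max principle.
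\end{proof}

\emph{The case $d=2$.} Take $\l=r^2$ and $\eta=r^{1/3}$. The first order operator $T-H_0$ satisfies $\|(T-H_0)(T-\l-ir)^{-1}\|\le C$. Therefore
$$
\|DVD\|_{HS}\le\|VD^2\|_{HS}\le\frac r\eta\,\|V(T-\l-ir)^{-1}\|_{HS}\le\frac{Cr}\eta\,\|V(H_0-\l-ir)^{-1}\|_{HS}.
$$
The square of the last norm equals $|\Omega|^{-1}\|V\|^2_{L^2(\Omega)}\sum_\xi\big((|\xi|^2-r^2)^2+r^2\big)^{-1}$, which is $O(1/r)$. Thus $\|DVD\|_{HS}^2=O(r^{1/3})$ uniformly in $k$. It remains to apply Lemma \ref{LHS} and \eqref{shift} for $T$.

\smallskip
\emph{The case $d=3$.} Here $T=H_0$. We show that for each fixed $\eta>0$ and $\l=r^2$
\begin{equation}\label{HS3}
\mn{\,r^{-1}\|DVD\|_{HS}^2\,}=0 .
\end{equation}
By Lemma \ref{LHS} and \eqref{shift}, this gives $\mn{r^{-1}(\cN-\cN_0)(r^2,k)}\le C\eta$. The theorem then follows as $\eta\to0$.

Put $g(\xi)=(||\xi|^2-\l|+\eta)^{-1}$. Then
$$
\|DVD\|_{HS}^2=\sum_{b\ne0}|\widehat V_b|^2I_b,\qquad I_b=\sum_{\xi\in\G^*+k}g(\xi)g(\xi+b).
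$$
For $L\ge0$ let $J_L$ be the sum of $g(\xi)^2$ over the points with $||\xi|^2-\l|\ge L$. Put $\nu(t)=\sup_k\big(\cN_0(t+1,k)-\cN_0(t,k)\big)$. By \eqref{shift} we have $\int_{-1}^E\nu(t)\,dt=O(E^{3/2})$. Also
$$
\sup_kJ_L\le C_\eta\int_{|t-\l|\ge L-1}\frac{\nu(t)\,dt}{(1+|t-\l|)^2}.
$$
Integrating over dyadic intervals in $\l$, we get $\mn{J_L/r}\le C_\eta/(1+L)$.

Fix $b\ne0$. Consider first the terms of $I_b$ in which $|\xi|^2$ or $|\xi+b|^2$ is at a distance $\ge L$ from $\l$. They sum to at most $2(J_0J_L)^{1/2}$. In the other terms $\lan\xi,b\ran=O_{b,L}(1)$. The orthogonal projection along $b$ maps these $\xi$, with bounded multiplicity, to points of a shifted planar lattice with $|\xi_\perp|^2=r^2+O_{b,L}(1)$. By the classical bound in the circle problem, which is uniform in the shift, there are $O_{b,L}(r^{2/3})$ of them.

Hence $\mn{I_b/r}\le C_\eta(1+L)^{-1/2}$ for every $L$, and so $\mn{I_b/r}=0$. Since $I_b\le J_0$ for all $b$ and $\sum|\widehat V_b|^2<\infty$, we obtain \eqref{HS3}. Theorem \ref{TF} is proved. \qed

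\section{Proofs of the main results}\label{S6}

\begin{proof}[Proof of Theorem \ref{T2}]
\emph{ii}) By \eqref{mult}, $m(r^2+\bar V)=\vk r^{(d-1)/2}\osc X(r,\cdot)$. The functional $\osc$ is Lipschitz in the supremum norm. We combine Theorem \ref{TF}, the equidistribution of $\omega(r)$ in $\dG$ and the convergence $F_M\to F$. This gives the limit law, and also
$$
\frac1R\int_1^R\osc X(r,\cdot)\,dr\to\gc .
$$
Integration by parts yields \eqref{intm}.

\emph{i}) A non-trivial character of $\dG$ takes the value $e^{i\tau r}$ at $\omega(r)$, for some $\tau\ne0$. The sequence $\tau r_j=cj^{1/d}$ is equidistributed modulo $2\pi$. Hence $\omega(r_j)$ is equidistributed in $\dG$, and $f_j=F_M(\omega(r_j),\cdot)$ converges in distribution to $F_M$. It remains to show that for each $\ve\in(0,\frac13)$ the upper density of the set $\{j:\|Y_j-f_j\|_\infty>3\ve\}$ tends to zero as $M\to\infty$.

Let $\delta_M=\mn{X-F_M}$. Let $\mathcal B$ be the set of $\l$ such that $\sup_k|X(\sqrt\l,k)-F_M(\omega(\sqrt\l),k)|>\ve$. Its upper density is $O(\delta_M/\ve)$. Fix $L\ge1$. We call $j$ \emph{good} if $\|f_j\|_\infty\le L$ and
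$$
\big|\mathcal B\cap[r_j^2-2Ls_j,\ r_j^2+2Ls_j]\big|<\ve s_j .
$$
For $j\in[N,2N]$ each $\l$ lies in $O(Ls_NN/r_N^2)$ of these intervals. By Markov's inequality, the indices which are not good have upper density $O(L^{-1}+L\delta_M\ve^{-2})$.

Let $j$ be good and large, and let $k\in\B$. Each of the intervals $\pm[2\ve,3\ve]$ contains a point $t$ such that $\l=r_j^2-s_j(f_j(k)-t)\notin\mathcal B$. For this $\l$ the definitions of $r_j$ and $s_j$ give
$$
\cN(\l+\bar V,k)=j+\vk\,r_j^{\frac{d-1}2}\big(t+\vartheta\ve+o(1)\big),\qquad|\vartheta|\le1,
$$
uniformly in $k$. The right side is greater than $j$ for the positive $t$, and less than $j$ for the negative $t$. So $\l_j(k)-\bar V$ lies between the two values of $\l$, and $\|Y_j-f_j\|_\infty\le3\ve$. Now let $M\to\infty$ and then $L\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
The left side of \eqref{intm} equals $\sum_j|\sigma_j\cap(-\infty,E]|$. By Weyl's law, $\l_j(k)=r_j^2(1+o(1))$ uniformly in $k$. Hence, for each $\ve>0$ and large $N$, the sum $\gS_N$ lies between the values of \eqref{intm} at $E=(1\pm\ve)r_N^2$. Therefore
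$$
\gS_N=\frac{4\vk\gc+o(1)}{d+3}\,(N/w)^{\frac{d+3}{2d}} .
$$
Substituting the values of $w$ and $\vk$, we obtain \eqref{main}.

The upper bound in \eqref{two} follows by summing \eqref{blocks} over dyadic $M$. For $d=2$ we use $\min\{1,\ga M^{3/2}\}\le\ga^{1/10}M^{3/20}$ and $\frac3{20}<\frac16$. For $d=3$ we have $\ga=1$.

A real function $f$ on $\B$ differs from a constant by at most $\frac12\osc f$, and the mean of $|\cos|$ is $2/\pi$. Hence $\osc f\ge\pi|\widehat f(n)|$ for $n\ne0$. We apply this to $F$. Since $\omega_n$ is uniformly distributed, we get $\gc\ge2|a_n||n|^{-(d+1)/2}$ for all $n\ne0$. This is the lower bound in \eqref{two}.
\end{proof}

\section{Examples}\label{S7}

\begin{proof}[Proof of Example \ref{E1}]
A non-constant analytic function has an absolutely continuous distribution of values. So if no $\phi_v$ is constant, then $a_n(tA)\to0$ for each $n\ne0$ by the Riemann--Lebesgue lemma. Hence $\ga\to0$. If some $\phi_v$ is constant, then $|a_v(tA)|=1$, and $\ga\ge(\ell/|v|)^{3/2}$ for all $t$. Both statements now follow from \eqref{two}.
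\end{proof}

\begin{proof}[Proof of Example \ref{E2}]
A bounded potential changes $\gS_N$ by $O(N)$, so we take $V=0$. The function $X(r,\cdot)$ has mean zero, whence $|X(r,0)|\le\osc X(r,\cdot)$. It is enough to show that the mean of $|X(r,0)|$ over $[R,2R]$ tends to infinity.

Let $r_3(m)=\#\{n\in\Z^3:|n|^2=m\}$. Take $\varphi\in C_0^\infty(1,2)$ with integral $1$. By the Poisson formula,
$$
\lim_{R\to\infty}\frac1R\int\varphi(r/R)X(r,0)\cos(\tau r)\,dr=\begin{cases}-r_3(m)/(2m),&\tau^2=m\in\{1,2,\dots\},\\0,&\text{otherwise}.\end{cases}
$$
Let $\mathcal M$ be a finite set of square-free positive integers, and let $c_m$ be real numbers with $\sum c_m^2=1$. The Riesz product $\prod_{m\in\mathcal M}(1+ic_m\cos(r\sqrt m))$ is bounded by $e^{1/2}$. We test $X(r,0)$ against it. Square roots of square-free integers are rationally independent, so only the linear terms of the product contribute. Choosing the best $c_m$, we obtain
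$$
\liminf_{R\to\infty}\frac1R\int_R^{2R}|X(r,0)|\,dr\ge c\Big(\sum_{m\in\mathcal M}\frac{r_3(m)^2}{m^2}\Big)^{1/2}.
$$
We have $\sum_{L<m\le2L}r_3(m)\asymp L^{3/2}$. So the series $\sum r_3(m)^2/m^2$ over all $m$ diverges, by the Cauchy--Schwarz inequality. The classical formula of Hurwitz gives $r_3(f^2m)\le Cf^{5/4}r_3(m)$ for square-free $m$. Hence the series over square-free $m$ diverges too.
\end{proof}

\begin{thebibliography}{GOZZ23}

\bibitem[BCDL93]{BCDL93} P. Bleher, Z. Cheng, F. Dyson, J. Lebowitz, Distribution of the error term for the number of lattice points inside a shifted circle, Comm. Math. Phys. 154 (1993), 433--469.

\bibitem[BD15]{BD15} J. Bourgain, C. Demeter, The proof of the $l^2$ decoupling conjecture, Ann. of Math. 182 (2015), 351--389.

\bibitem[CGG18]{CGG18} L. Colzani, B. Gariboldi, G. Gigante, $L^p$ norms of the lattice point discrepancy, arXiv:1805.06520.

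\bibitem[DT82]{DT82} B. Dahlberg, E. Trubowitz, A remark on two dimensional periodic potentials, Comment. Math. Helv. 57 (1982), 130--134.

\bibitem[E89]{E89} G. Eskin, Inverse spectral problem for the Schr\"odinger equation with periodic vector potential, Comm. Math. Phys. 125 (1989), 263--300.

\bibitem[GOZZ23]{GOZZ23} S. Guo, C. Oh, R. Zhang, P. Zorin-Kranich, Decoupling inequalities for quadratic forms, Duke Math. J. 172 (2023); arXiv:2011.09451.

\bibitem[HB92]{HB92} D. R. Heath-Brown, The distribution and moments of the error term in the Dirichlet divisor problem, Acta Arith. 60 (1992), 389--415.

\bibitem[H03]{H03} M. N. Huxley, Exponential sums and lattice points III, Proc. London Math. Soc. 87 (2003), 591--609.

\bibitem[K98]{K98} E. Korotyaev, Estimates of periodic potentials in terms of gap lengths, Comm. Math. Phys. 197 (1998), 521--526.

\bibitem[KS22]{KS22} E. Korotyaev, N. Saburova, Two-sided estimates of total bandwidth for Schr\"odinger operators on periodic graphs, Commun. Pure Appl. Anal. 21 (2022).

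\bibitem[Ku16]{Ku16} P. Kuchment, An overview of periodic elliptic operators, Bull. Amer. Math. Soc. 53 (2016), 343--414.

\bibitem[L92]{L92} Y. Last, On the measure of gaps and spectra for discrete 1D Schr\"odinger operators, Comm. Math. Phys. 149 (1992), 347--360.

\bibitem[P08]{P08} L. Parnovski, Bethe--Sommerfeld conjecture, Ann. Henri Poincar\'e 9 (2008), 457--508.

\bibitem[PS01]{PS01} L. Parnovski, A. V. Sobolev, Lattice points, perturbation theory and the periodic polyharmonic operator, Ann. Henri Poincar\'e 2 (2001), 573--581.

\bibitem[PS10]{PS10} L. Parnovski, A. V. Sobolev, Bethe--Sommerfeld conjecture for periodic operators with strong perturbations, Invent. Math. 181 (2010), 467--540.

\bibitem[PrS07]{PrS07} M. Pramanik, A. Seeger, $L^p$ regularity of averages over curves and bounds for associated maximal operators, Amer. J. Math. 129 (2007), 61--103.

\bibitem[R55]{R55} C. A. Rogers, Mean values over the space of lattices, Acta Math. 94 (1955), 249--287.

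\bibitem[Sa26]{Sa26} N. Saburova, On the measure of spectra for discrete Schr\"odinger operators on periodic graphs, arXiv:2603.29898.

\bibitem[Sk85]{Sk85} M. M. Skriganov, Geometric and arithmetic methods in the spectral theory of multidimensional periodic operators, Trudy Mat. Inst. Steklov. 171 (1985).

\bibitem[SS06]{SS06} M. M. Skriganov, A. V. Sobolev, Asymptotic bounds for spectral bands of periodic Schr\"odinger operators, St. Petersburg Math. J. 17 (2006), 207--216.

\end{thebibliography}

\end{document}
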